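# Infinitely many exotic Lagrangian tori in ℝ⁴

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many pairwise inequivalent Lagrangian tori in standard symplectic ℝ⁴, all with the area and Maslov classes of the product torus T(1,2). None is Hamiltonian isotopic to a product torus or a Chekanov torus. This disproves the conjectured classification of Lagrangian tori in ℝ⁴. The tori are distinguished by a count of holomorphic curves of genus one.

## 1. Introduction

Normalise the symplectic form $\omega_0$ on $\mathbb R^4=\mathbb C^2$ so that the unit disc in each factor has area 1. Let $T(a,b)$ be the product of circles enclosing areas $a$ and $b$.

The study of Lagrangian cobordisms between hyperplane slices, from Eliashberg [El] to Datta [Da], grew out of the Lagrangian knot problem [EP]. Its basic closed case asks for the Lagrangian tori in $\mathbb R^4$ up to Hamiltonian isotopy. The following was known.

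- Chekanov [Ch] found a monotone torus that is not Hamiltonian isotopic to a product torus. Its rescalings have remained the only such examples since 1996.
- All Lagrangian tori in $\mathbb R^4$ are Lagrangian isotopic [DGI]. Tori that link a conic suitably are Hamiltonian isotopic to product or Chekanov tori [DR].
- There are infinite families of exotic tori in $\mathbb R^6$ [Au], in Darboux charts of dimension at least six [Br], and in $\mathbb{CP}^2$ [Vi]. For other 4-manifolds see [BHS].

It is a folklore conjecture that every non-monotone Lagrangian torus in $\mathbb R^4$ is Hamiltonian isotopic to a product torus; see [Co, §5] and [HZ]. We show that this is false.

**Main Theorem.** *There are Lagrangian tori $L_2,L_3,L_4,\dots\subset\mathbb R^4$ with the following properties.*

1. *As for $T(1,2)$, the group $H_2(\mathbb R^4,L_k)$ has a basis of two classes of Maslov index 2, with areas 1 and 2.*
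2. *No symplectomorphism of $\mathbb R^4$ takes $L_k$ to a product torus or a Chekanov torus.*
3. *No symplectomorphism of $\mathbb R^4$ takes $L_k$ to $L_l$ for $k\ne l$.*

The classification of *monotone* tori [PS, Open Problem 4] is not settled here.

**Method.** As in [Da], we control bubbling by working at the smallest areas, and we analyse the boundaries of moduli spaces. The main curves we count have genus one, area 1 and Maslov index 0. Their count is not invariant. We correct it by counts of planes and cylinders to get an integer $N(J)$, and prove that $N(J)$ is independent of $J$ as soon as $|N(J)|\ge2$ for one $J$ (§§3–5). We then construct tori with $|N|=k$ (§§6–7).

The use of broken fibres follows [DGI], and the asymptotic intersection arguments follow [HL]. Section 3 is a version of the polygon calculus of [HS]. The construction was suggested by the non-thickenable solid tori of [EH] and by Giroux's weak fillings of $T^3$ [Gi]. The deformation of $J$ by a holomorphic 2-form is modelled on [LP].

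## 2. Conventions and standard tools

Let $L\subset\mathbb C^2$ be a Lagrangian torus. Fix a Weinstein chart $(p,q)\in\mathbb R^2\times\mathbb R^2/\mathbb Z^2$ in which $\omega_0=\sum dp_i\wedge dq_i$. On the symplectization $W=\{p\neq0\}$ use
$$J_{\rm cyl}\,\partial_{p_i}=|p|^{-1}\partial_{q_i}.$$
This structure is invariant under $\mathbb R\times T^2$. Write $p=e^s(\cos\vartheta,\sin\vartheta)$.

For each nonzero $\xi\in\mathbb Z^2$ there is a circle of closed Reeb orbits of *type* $\xi$, given by $p\in\mathbb R_+\xi$ and $q=q_0+t\xi$. The *label* of such an orbit is $\det(\xi,q_0)\in\mathbb R/\mathbb Z$. If $\xi$ is primitive, the label determines the orbit. We write $Z_\xi$ for a trivial cylinder of type $\xi$.

An almost complex structure $J$ on $\mathbb C^2\setminus L$ is *admissible* if it is tame, equals $J_{\rm cyl}$ near $L$, and is standard outside a compact set. It extends to $X\setminus L$, where $X=\mathbb{CP}^1\times\mathbb{CP}^1$. There it is tamed by a split form whose factors have equal large area and which agrees with $\omega_0$ on a large bidisc.

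A *curve* is a connected, nonconstant holomorphic curve of finite energy. A curve in $X\setminus L$ is *bounded* if it lies in $\mathbb C^2$. By the maximum principle, bounded curves stay in a fixed ball. The *class* of a bounded curve is the sum of the types of its ends. We write $\chi$ for the Euler characteristic of the punctured domain and $\mu$ for the Maslov index, which is even. For curves in $W$ we have $\mu=0$.

We use the following standard results. Unless stated otherwise, asymptotic orbits are free to move in their circles.

**(F1) Transversality** [DGI, We]. A curve in $X\setminus L$ has index $\operatorname{ind}=\mu-\chi$. For *generic* $J$, all simple punctured curves are regular. Two generic structures are joined by a *generic path*, for which the parametrised moduli spaces of simple punctured curves, and of pairs of distinct such curves, are regular. Almost every member of such a path is generic, and all simple curves along it have index at least $-1$. If at some time a simple curve has index $-1$, all other simple curves at that time are regular. It suffices to perturb just outside the cylindrical neighbourhood of $L$.

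**(F2) Compactness** [BEHWZ, CM]. Curves of bounded area, with fixed genus and types of ends, have a subsequence converging to a building. The labels converge. The building has a *top level* in $X\setminus L$ and lower levels in $W$. We call the union of the lower levels the *lower part*, and its connected components *pieces*.

In a piece, the types of the positive ends and the types of the negative ends have the same sum. The total length $\sum|\xi|$ of the positive ends is at least that of the negative ends, with equality only if the piece covers a trivial cylinder. The triangle inequality gives:

> (A) Every piece has a positive end. A piece with only one positive end covers a trivial cylinder.

The same holds for a single curve in $W$.

**(F3) Intersections** [Hu, Si, We]. For surfaces with ends, define $u\cdot u'$ by pushing the ends of $u'$ slightly in the $\vartheta$-direction and counting intersections. This pairing is symmetric, homotopy invariant, and additive over the levels of buildings. Put
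$$\Delta(u)=u\cdot u-\tfrac12\mu(u)+\chi(u).$$

- If $u,u'$ are curves with different images, then $u\cdot u'\ge0$. The inequality is strict if they meet, or if they have negative ends at covers of the same orbit. Two simple negative ends at the same orbit contribute the winding number of their difference.
- If $u$ is simple, then $\Delta(u)\ge0$, and $\Delta(u)=0$ implies that $u$ is embedded.

Here is the asymptotic calculation behind these forms of positivity and adjunction. In the invariant trivialisation, the normal equation along a trivial cylinder is $\eta_s+i\eta_t+\operatorname{Re}\eta=0$. Its modes that decay as $s\to-\infty$ have winding number at least 1. Those that decay as $s\to+\infty$ have winding number at most 0.

For a limit building without nodes, with components $u_i$, additivity gives
$$\Delta=\sum_i\Delta(u_i)+2\sum_{i<j\ \text{in the same level}}u_i\cdot u_j.\tag{1}$$
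If two surfaces in $\mathbb C^2\setminus L$ have the same types of ends, their difference is a cycle in $\mathbb R^4$ and has square zero. Hence
$$2\,u\cdot u'=u\cdot u+u'\cdot u'.\tag{2}$$

**(F4) Automatic transversality** [We, Theorem 1]. An immersed genus zero curve with at most one negative end and nonnegative index is regular. This also holds with the negative orbit fixed, which lowers the index by one.

**(F5) Gluing and orientations** [Bo, BM]. Consider two-level buildings without nodes, made of simple curves joined along simple orbits. Suppose the components are regular, in the parametrised sense if $J$ varies, and the conditions matching the labels are transverse. Then these buildings form a collared boundary stratum of the compactified moduli space.

The moduli spaces have coherent orientations. The boundary orientation is the fibre product orientation, up to a sign depending only on the combinatorial type. Exchanging two free negative ends of the same primitive type reverses the orientation, because their Conley–Zehnder index is 0.

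We never glue multiple covers or nodal curves. We avoid them by the following elementary fact.

> **Degree principle.** Let $M$ be an oriented surface with boundary and $h:M\to S^1$ a continuous map. Suppose $h$ has only countably many limits along divergent sequences. Then $h$ is proper over the complement of this closed countable set, and $h|_{\partial M}$ has degree zero over each point of the complement.

## 3. Curves in the symplectization

For a curve $v$ in $W$, or for a lower part $v$, put $f_v(\xi)=v\cdot Z_\xi\ge0$.

**Lemma 1.** *The function $f_v$ extends continuously to $\mathbb R^2$ and is linear on the sectors between the rays of the ends of $v$. An end $\eta$ contributes along $\mathbb R_+\eta$ the same kink as $\pm\max(0,\det(\eta,\cdot))$, with the sign $+$ for positive ends. Moreover,*
$$v\cdot v'=\sum_{\eta\text{ negative end of }v'}f_v(\eta)+\sum_{\eta\text{ positive end of }v}f_{v'}(\eta).\tag{3}$$

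*Proof.* Slice $v$ at the angle $\vartheta$ of $\xi$. This gives a 1-cycle in $T^2$, whose intersection number with $\xi$ is $f_v(\xi)$. The class of the slice changes only when $\vartheta$ crosses the ray of an end $\eta$, and then by $\pm\eta$. The signs are fixed by the holomorphic cylinder $\{p_2=-1,\ q_2=0\}$, for which $f(x,y)=\max(0,-y)$. For (3), translate $v'$ far above $v$. ∎

**Lemma 2.** *For a curve $v$ in $W$, the labels of the positive ends and those of the negative ends have the same sum modulo $\frac12\mathbb Z$.*

*Proof.* On complex lines, $dq_1\wedge dq_2=ds\wedge d\vartheta$. By Stokes' theorem the latter form integrates to zero over $v$. So the projection of $v$ to $T^2$ has area zero. Translating its boundary geodesics to pass through the origin changes the area by the signed sum of their labels. The resulting chain has the area of a lattice polygon, modulo $\mathbb Z$. ∎

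A *cap* is a cylinder in $W$ with positive ends $\pm\xi$, where $\xi$ is primitive. Since $f_v$ is nonnegative and has integral slopes, Lemma 1 gives $f_v=\max(0,\pm\det(\xi,\cdot))$. By (3), $\Delta(v)=0$.

For $\xi=(1,0)$, call a cap *outer* if $f_v(x,y)=\max(0,-y)$. The cylinders $\{p_2=c,\ q_2=c'\}$ with $c<0$ are outer caps and foliate $\{p_2<0\}$. Any outer cap meets one of them and has intersection number zero with it. So these are all the outer caps.

Next let $v$ be a pair of pants with linearly independent positive ends $\xi_1,\xi_2$ and negative end $\xi_1+\xi_2$. Outside the cone spanned by $\xi_1,\xi_2$, the function $f_v$ is linear and nonnegative on a sector of angle greater than $\pi$. So it vanishes there. Hence
$$f_v(\xi_1+\xi_2)=v\cdot v=|\det(\xi_1,\xi_2)|,\qquad \Delta(v)=|\det(\xi_1,\xi_2)|-1.\tag{4}$$
By (A), a genus zero piece without nodes that has these ends consists of one such curve and trivial cylinders.

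**Lemma 3.** *If $\xi_1,\xi_2$ is a basis of $\mathbb Z^2$, then up to $\mathbb R$-translation there is exactly one such pair of pants with prescribed positive orbits. It is regular.*

*Proof.* Regularity follows from (4) and (F4).

*Uniqueness.* Any two such curves $v,v'$ have $v\cdot v'=1$. Translate by $T^2$ so that they share their negative orbit. By (4), each approaches that orbit with winding number one. The stabiliser $\mathbb R\times S^1$ of the trivial cylinder acts transitively on the nonzero modes of winding one, so we can make the leading terms agree. If then $v\neq v'$, their difference winds at least twice and $v\cdot v'\ge2$, a contradiction.

So there is at most one $\mathbb R\times T^2$-orbit of such curves. Finally, $T^2$ acts simply transitively on pairs of positive orbits.

*Existence.* Choose a chart for the Clifford torus in $\mathbb{CP}^2$ in which the three toric discs have types $\xi_1,\xi_2$ and $\xi_3=-\xi_1-\xi_2$. Stretch the neck along the torus, keeping the coordinate lines holomorphic. Follow the line through a point of the torus and a point in the middle of the neck. Choose the second point to have an irrational direction $\vartheta_0$ between $\xi_1$ and $\xi_2$.

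The limit is a tree. It has a component $b$ in $T^*T^2$, and a component $v$ in $W$ passing through the direction $\vartheta_0$. In this proof, pieces include the bottom level. Each piece has at least two ends. By positivity of intersection with the coordinate lines, the top level has at most three components. If it has three, they represent the three disc classes.

Suppose the piece containing $v$ has two ends. Then $v$ is its only nontrivial component, so $b$ lies in another piece. The tree is therefore a chain: plane, piece, cylinder, piece, plane. The two pieces have ends $\pm\xi_i$ and $\pm\xi_j$ with $i\ne j$. The cap $v$ then meets a trivial cylinder of the other piece. This is impossible in a limit of embedded curves.

So there is a single piece, with ends $\xi_1,\xi_2,\xi_3$. It consists of one pair of pants and three chains of cylinders. If the pair of pants had three positive ends, it would be the only nontrivial component, whereas $v\neq b$. By (A), it therefore has two positive ends $\xi_i,\xi_j$. The only other nontrivial component lies in the chain starting at its negative end, and must be $b$. Thus $v$ is the pair of pants.

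The curve $v$ meets trivial cylinders with directions arbitrarily close to $\vartheta_0$. Hence $\vartheta_0$ lies in the support of $f_v$, which forces $\{i,j\}=\{1,2\}$. ∎

## 4. Curves in the complement of the torus

Put
$$\beta=(1,0),\qquad\gamma_m=(m,1),\qquad\mathbb H=\{(x,y):y\ge0\}.$$
In §§4–5 we make the following assumption.

> **(H)** The class $(x,y)$ has area $x$ and Maslov index $2(x-y)$. For some admissible $J$ there is a bounded plane with end $\beta$ and $\Delta=0$.

In particular, a limit of bounded curves of area 1 has exactly one nonconstant top-level component, and that component is simple.

Let $\mathcal D$ be the space of bounded planes with end $\beta$ and $\Delta=0$.

**Lemma 4.** *For every admissible $J$, the label map $\mathcal D\to S^1$ is a diffeomorphism.*

*Proof.* In a limit of such planes, each piece is attached to the unique top-level curve only once, because the genus is zero. By (A) and stability there is no degeneration. So the space of these planes over any path of structures is compact. By (F4), the map given by label and time is a local diffeomorphism. By (H), it is onto. Finally, $D\cdot D'=0$ for $D,D'\in\mathcal D$ by (2), so distinct planes have distinct labels. ∎

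Let $\mathcal M(g,m,r)$ be the space of bounded curves $u$ of genus $g$, with one end $\gamma_m$ and $r$ ordered ends $-\beta$, such that
$$\Delta(u)=0,\qquad u\cdot D=0\quad(D\in\mathcal D).$$
These curves are simple, and
$$\operatorname{ind}u=2g+2m-r-3,\qquad u\cdot u=2g+m-2.\tag{5}$$
Let $e$ be the label of the end $\gamma_m$, and let $e_1,\dots,e_r$ be the other labels. We need seven of these spaces.

| Space | $(g,m,r)$ | Area | Index |
|---|---|---|---|
| $\mathcal P$ | (0,1,0) | 1 | −1 |
| $\mathcal A$ | (0,2,1) | 1 | 0 |
| $\mathcal C$ | (1,1,0) | 1 | 1 |
| $\mathcal E$ | (0,2,0) | 2 | 1 |
| $\mathcal T$ | (0,3,2) | 1 | 1 |
| $\mathcal G$ | (1,2,1) | 1 | 2 |
| $\mathcal B$ | (0,3,1) | 2 | 2 |

The invariant will be defined by $\mathcal C,\mathcal E$ and $\mathcal A$. The last three spaces are used only to remove one choice from its definition.

### A barrier coming from infinity

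**Lemma 5.** *Let $J$ belong to a generic path.*

*(a) All ends of a bounded curve of class $\gamma_1$ lie in $\mathbb H$.*

*(b) Suppose $\mathcal A(J)\ne\emptyset$. Then all ends of all bounded curves lie in $\mathbb H$. Moreover, there is an orbit of type $-\beta$ such that no bounded curve with an end in $\{y>0\}$ has an end at a cover of this orbit.*

*Proof.* Consider the connected component of the space of spheres in $X\setminus L$ that contains $\{\infty\}\times\mathbb{CP}^1$. These spheres are embedded and regular, and they sweep out an open set. They have minimal area. If they stayed in a compact subset of $X\setminus L$, this open set would be compact, which is impossible.

So a sequence of these spheres converges to a building with nonempty lower part. Since the area is minimal, the building has no nodes. Let $F_i$ be its top-level components, and let $f$ be the function of its lower part. The lower part has no negative ends, so $f$ is convex and not identically zero. Thus $K=\{f=0\}$ is a convex cone other than $\mathbb R^2$.

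Every bounded curve $u$ is disjoint from the sphere at infinity, so
$$0=\sum_iF_i\cdot u+\sum_{\xi\text{ end of }u}f(\xi).\tag{6}$$
If $u$ is simple and $u\cdot u\ge0$, all terms are nonnegative, and the ends of $u$ lie in $K$. In particular $\beta\in K$.

For simple $u$ we have $2u\cdot u=\operatorname{ind}u-\chi(u)+2\Delta(u)$. So $u\cdot u<0$ is possible only for a plane of Maslov index zero. If such a plane is bounded, its end is a positive multiple of $\gamma_1$.

(b) Apply (6) to a curve in $\mathcal A$. It gives $-\beta,\gamma_2\in K$, so $K=\mathbb H$. The kinks of $f$ are exactly the rays of the ends of the $F_i$. Hence no $F_i$ has an end in $\{y>0\}$, and some $F_i$ has an end at a cover of an orbit of type $-\beta$.

It follows that no $F_i$ covers a curve with an end in $\{y>0\}$. So for every simple bounded $u$, all terms of (6) are nonnegative, and therefore vanish. Both assertions follow, the second by (F3).

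(a) Let $u$ have class $\gamma_1$. We may assume it is not a plane. Then $\operatorname{ind}u\ge0$ and $u\cdot u\geq0$. If $J$ has a simple curve of negative index, then $u$ is regular and persists to a nearby generic structure. So we may assume that all simple curves have nonnegative index. By Riemann–Hurwitz, so do their covers.

Let $s_j\ge2$ be the numbers of ends of the pieces of the broken sphere. Then
$$\sum_i\operatorname{ind}F_i+\sum_j(s_j-2)=2.$$
The building is a tree whose leaves are planes, and planes have odd index. So there are exactly two planes, both of index 1, and every $s_j$ equals 2.

Only one $F_i$ meets the lines at infinity, so one of the planes is bounded. It has Maslov index 2 and positive area. Its end is therefore $\xi=\beta+n\gamma_1$ with $n\ge0$. The adjacent piece is a cap, so $K$ lies in a half-plane bounded by $\mathbb R\xi$.

Now $K$ contains $\beta$ and the ends of $u$, hence also their sum $\gamma_1$. For $n\ge1$, the vectors $\beta$ and $\gamma_1$ lie strictly on opposite sides of $\mathbb R\xi$. Hence $n=0$ and $K\subset\mathbb H$. ∎

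**Lemma 6.** *Suppose a limit of curves in $\mathcal M(g,m,r)$ has all its top-level ends in $\mathbb H$. Then its nonconstant top-level components are covers of planes in $\mathcal D$, together with one simple* main curve. *The main curve has one end $\gamma_{m'}$, and its other ends are negative multiples of $\beta$.*

*Proof.* By additivity and positivity, each top-level component has intersection number zero with $D$. By Lemma 4 and (F3), a component with an end at a positive multiple of $\beta$ covers a plane in $\mathcal D$. The $y$-coordinates of all top-level ends are nonnegative and sum to 1. Finally, a component all of whose ends are negative multiples of $\beta$ would have negative area. ∎

### Boundaries

There are three ways to produce boundary points of $\mathcal M(g,m,r)$.

- **Join.** Take $u\in\mathcal M(g-1,m+1,r+1)$. Attach a pair of pants to its end $\gamma_{m+1}$ and its last end $-\beta$. The new label is $e(u)+e_{r+1}(u)+\text{const}$.
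- **Capping.** Take $u\in\mathcal M(g,m,r+1)$. Connect its last end by an outer cap to the matching plane in $\mathcal D$. The new label is $e(u)$.
- **Sum.** Take $u\in\mathcal M(g,m-1,r)$ and $D\in\mathcal D$. Attach a pair of pants to the ends $\gamma_{m-1}$ and $\beta$. The new label is $e(u)+\operatorname{label}(D)+\text{const}$.

The remaining ends continue by trivial cylinders. The formulas for the labels follow from $T^2$-equivariance.

In each case the nontrivial lower curve $v$ has $\Delta(v)=0$. Also, $f_v$ vanishes at $\beta$ and at the types of the accompanying trivial cylinders. By additivity, the glued curves lie in $\mathcal M(g,m,r)$.

By §3, Lemma 4 and (F5), each operation identifies its domain, when regular, with a boundary stratum. The lower curves and the planes $D$ form connected regular families. So each identification respects orientations up to one overall sign.

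**Proposition 7.** *Let $J$ belong to a generic path. Consider broken or nodal $J$-holomorphic limits of curves along the path.*

1. *There are no such limits of $\mathcal P$ or $\mathcal A$. A limit of $\mathcal T$ has $e_1=e_2$.*
2. *A limit of $\mathcal E$ is a capping of a curve in $\mathcal A$, or contains a curve in $\mathcal P$.*
3. *A limit of $\mathcal C$ is a join of a curve in $\mathcal A$, or its main curve is a plane of index $-1$ whose label is the limit of $e$.*

*If $J$ is generic and $\mathcal A(J)\neq\emptyset$, the following also hold.*

4. *Apart from countably many limiting values of $e+e_1$, a limit of $\mathcal G$ is a join of a curve in $\mathcal T$.*
5. *Apart from countably many limiting values of $e$, a limit of $\mathcal B$ is a capping of a curve in $\mathcal T$, or a sum of a pair in $\mathcal A\times\mathcal D$.*

*Proof.* Suppose a limit has no nodes and its nontrivial components are simple and distinct. Then every term of (1) vanishes. We use this without comment to place components in the stated moduli spaces.

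*Genus zero.* A node would separate the building. The side without the end $\gamma_m$ would have nonpositive area, so it would be constant, contradicting stability. So there are no nodes.

If the top level is a single curve, each piece has one positive end and covers a trivial cylinder. There is then no breaking unless two ends converge to the same orbit. This proves item 1. In items 2 and 5 it leaves the case of two top-level curves of area 1, joined by one piece.

For item 2, suppose first that both curves are planes. Their Maslov indices are nonnegative and sum to 2, so one of them lies in $\mathcal P$.

Otherwise a cap joins a plane with end $\xi$ to a cylinder with ends $-\xi,\gamma_2$. Their indices are $\mu(\xi)-1$ and $2-\mu(\xi)$. So $\xi=\gamma_1$ or $\xi=\beta$. In the first case the plane lies in $\mathcal P$. In the second case the cylinder lies in $\mathcal A$. The cap $v$ is then outer, because (1) gives $f_v(\gamma_2)=0$.

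For item 5, Lemmas 5(b) and 6 show that the two curves are a main curve $u$ and a plane in $\mathcal D$. There are four possibilities for the negative ends of the piece joining them.

- There are none. This is a capping, as above.
- There is only $\gamma_3$. This is a sum.
- There is only $-\beta$. Then $u$ has ends $\gamma_3,-2\beta$ and index 0. There are countably many such $u$, and the limit of $e$ is the label of the end $\gamma_3$ of $u$.
- Both occur. Then $u$ is a plane of index $-1$, which genericity excludes.

*Genus one.* In items 3 and 4 the area is 1. By Lemmas 5 and 6, the only nonconstant top-level component is a main curve $u$. Let $c\ge0$ be $\chi(u)$ minus the Euler characteristic of the converging curves. The index of $u$ is lower than theirs by $c$. If there is a node, then $c\ge2$. If $c=0$, there is no degeneration.

If $c=1$, the lower part consists of a pair of pants and cylinders. Given the ends of $u$, the cylinders are trivial, and the pair of pants has positive ends $\gamma_{m+j},-j\beta$ and negative end $\gamma_m$. By (1) and (4), $j=1$. So the limit is a join.

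If $c\ge2$ in item 3, then $u$ is a plane of index $-1$, and (A) gives the statement about labels. If $c\ge2$ in item 4, then $u$ has index 0. There are countably many such curves. By Lemma 2, each determines the limit of $e+e_1$ modulo $\frac12\mathbb Z$. ∎

## 5. The invariant

Call $\theta\in\mathbb R/\mathbb Z$ *free* for $J$ if some neighbourhood of $\theta$ contains no label of an end $-\beta$ of a curve in $\mathcal A,\mathcal T,\mathcal G$ or $\mathcal B$.

**Lemma 8.** *Let $J_t$ be a generic path with $\mathcal A(J_{t_0})\ne\emptyset$. Then some $\theta$ is free for all $J_t$ with $t$ near $t_0$.*

*Proof.* Let $\theta$ be the label of the orbit in Lemma 5(b). If the claim fails, we obtain a $J_{t_0}$-holomorphic limit building with a negative end at that orbit.

All ends of its lower part $v$ lie in $\mathbb H$. So $f_v$ is linear and nonnegative on the lower half-plane, and hence $f_v(-\beta)=0$. By (F3), any lower component with a negative end at a cover of our orbit covers the trivial cylinder.

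Following these components upwards, we find a top-level end at a cover of the orbit. By Lemma 6 it belongs to the main curve. This contradicts Lemma 5(b). ∎

**Lemma 9.** *Let $J$ be generic, and let $I\subset\mathbb R/\mathbb Z$ be an arc with free endpoints. Then the signed number $a(I)$ of curves in $\mathcal A$ with $e_1\in I$ is zero.*

*Proof.* We may assume $\mathcal A\ne\emptyset$. Let $\mathcal T_I,\mathcal G_I,\mathcal B_I$ be the open and closed subsets on which $e_1\in I$. Write $\mathcal T_I=\mathcal T'\sqcup\mathcal T''$, where $e_2\notin I$ on $\mathcal T'$ and $e_2\in I$ on $\mathcal T''$.

By Proposition 7(1), $\mathcal T'$ is a closed 1-manifold. On $\mathcal T''$, exchanging the two ends $-\beta$ is a free orientation-reversing involution. It preserves both $e$ and $e+e_1+e_2$. So $\mathcal T''$ contributes zero to the signed count of any finite regular fibre of either map.

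Apply the degree principle to $e+e_1$ on $\mathcal G_I$, with its joins attached. Proposition 7(4) gives
$$\deg\big((e+e_1+e_2)|_{\mathcal T'}\big)=0.$$
The maps $e_1,e_2$ miss a free point, so they have degree zero. Hence $\deg(e|_{\mathcal T'})=0$.

Now apply the degree principle to $e$ on $\mathcal B_I$, with its cappings and sums attached. Proposition 7(5) and Lemma 4 give $a(I)=\pm\deg(e|_{\mathcal T'})=0$. ∎

Let $J$ be generic. By Proposition 7, $\mathcal A$ is finite, and $\mathcal C$ and $\mathcal E$ compactify to 1-manifolds with boundary $\mathcal A$. Fix the overall signs of their orientations so that $\partial\overline{\mathcal C}=\partial\overline{\mathcal E}=\mathcal A$. Shift $e$ on $\mathcal C$ by a constant so that its boundary value at $A$ is $e(A)+e_1(A)$. The boundary value on $\mathcal E$ is $e(A)$.

If $\mathcal A\neq\emptyset$, choose a real number $\theta$ representing a free point, and lift each $e_1(A)$ to $\tilde e_1(A)\in(\theta,\theta+1)$. Form the closed oriented 1-manifold
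$$\overline{\mathcal C}\ \cup\ (\mathcal A\times[0,1])\ \cup\ (-\overline{\mathcal E}).\tag{7}$$
Extend $e$ over it by $e(A,s)=e(A)+s\,\tilde e_1(A)$.

**Definition.** $N(J)$ is the degree of $e$ on the manifold (7).

Moving $\theta$ across an arc $I$ changes this degree by $\pm a(I)=0$. So $N(J)$ does not depend on $\theta$.

**Lemma 10.** *(a) The map $e$ is injective on $\mathcal E$.*

*(b) Suppose $\mathcal P(J_{t_0})\neq\emptyset$ on a generic path. Then $|N(J_t)|\le1$ for all generic $J_t$ with $t$ near $t_0$.*

*Proof.* (a) By (2) and (5), $E\cdot E'=0$ for $E,E'\in\mathcal E$. Apply (F3).

(b) Let $P\in\mathcal P(J_{t_0})$. We have $P\cdot P=-1$. Any genus one surface $C$ with a single end $\gamma_1$ and $\Delta=0$ has $C\cdot C=1$. So $C\cdot P=0$ by (2).

Apply this to the surface obtained by joining $A\in\mathcal A(J_{t_0})$ with its pair of pants $v$. We get
$$A\cdot P=-f_v(\gamma_1)=-1,$$
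which is impossible. So $\mathcal A$ is empty at $t_0$, and by compactness also at nearby times.

Suppose curves in $\mathcal C(J_t)$ had labels tending to the label of $P$ as $t\to t_0$. By Proposition 7(3), the main curve $u$ of their limit has a single end, at the orbit of $P$. By additivity, $u\cdot P=0$. This is false both for $u=P$ and for $u\ne P$.

Thus, near $t_0$, the map $e$ is not surjective on $\mathcal C$ and is injective on $\mathcal E$. Its degrees on these two closed manifolds are $0$ and at most $1$ in absolute value. ∎

**Theorem 11.** *Assume (H). If $|N(J)|\ge2$ for one generic admissible $J$, then $N$ takes the same value for all generic admissible structures.*

*Proof.* Join two generic structures by a generic path, and fix a time $t_0$.

Suppose $\mathcal P(J_{t_0})=\emptyset$. By compactness, $\mathcal P$ is empty near $t_0$. Either $\mathcal A$ is also empty near $t_0$, or Lemma 8 provides a common free point.

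Between two generic times near $t_0$, the parametrised version of (7) is an oriented surface. Its boundary is the difference of the two manifolds (7). By Proposition 7, the limits of $e$ along divergent sequences come from the countably many planes of index $-1$. The degree principle shows that $N$ is constant on the generic times near $t_0$.

If instead $\mathcal P(J_{t_0})\ne\emptyset$, then $|N|\le1$ near $t_0$ by Lemma 10.

Consider the function on generic times that equals $N$ where $|N|\ge2$, and equals $0$ elsewhere. It is constant near every $t_0$, and generic times are dense. Hence it is constant. ∎

## 6. Construction of the tori

Let $\widehat\Sigma=\{z_2^2=z_1^3+1\}\subset\mathbb C^2$, a once-punctured torus. Let $\varphi=|z_1|^2+|z_2|^2$ on it. We use $d^cf=-\frac1{4\pi}df\circ i$, so that $\omega_{\mathbb C}=dd^c|w|^2$ gives the unit disc in $\mathbb C$ area 1.

Choose a holomorphic coordinate $0<|z|<2$ at the puncture, and put
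$$\Sigma=\widehat\Sigma\setminus\{|z|<1\},\qquad Y=\mathbb C_w\times\widehat\Sigma,\qquad L=\{|w|=1\}\times\partial\Sigma.$$
Near $L$ use the coordinates
$$p_1=1-|w|^2,\quad q_1=-\frac{\arg w}{2\pi},\qquad p_2=|z|^2-1,\quad q_2=\frac{\arg z}{2\pi}.$$
The product complex structure has the form $\partial_{p_i}\mapsto a_i(p)\partial_{q_i}$ with $a_i>0$. Change the functions $a_i$ in a small neighbourhood of $p=0$ so that the structure becomes $J_{\rm cyl}$ near $L$. Call the result $J_0$. It preserves the tangent spaces of both factors of $Y$.

Choose closed real 1-forms $\zeta_1,\zeta_2$ on $\widehat\Sigma$ that vanish on $\{|z|<2\}$ and satisfy $\int\zeta_1\wedge\zeta_2=1$. Put $\zeta=\zeta_1+i\zeta_2$.

For a smooth function $V:\mathbb C\to\mathbb C$, let
$$\Theta=dw-V(w)\bar\zeta.$$
Define $J_V$ to equal $J_0$ over $\{|z|<2\}$. Elsewhere, define it by requiring $\Theta$ and the differential of the projection to $\widehat\Sigma$ to be complex linear. The form
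$$\tfrac{i}{2\pi}\Theta\wedge\bar\Theta=\omega_{\mathbb C}+\tfrac1\pi\operatorname{Im}(\bar V\,dw\wedge\zeta)-\tfrac1\pi|V|^2\,\zeta_1\wedge\zeta_2\tag{8}$$
is nonnegative on $J_V$-complex lines.

Fix $k\ge2$. Choose a smooth compactly supported function $\psi:\mathbb C\to\mathbb C$ equal to $w^{k+1}/(k+1)$ on $\{|w|\le2\}$. Put $V_1=\varepsilon\,\overline{\partial_w\psi}$.

**Lemma 12.** *For all small $\varepsilon>0$ there is a symplectic form $\Omega$ on $Y$ such that:*

- *$\Omega$ tames $J_{V_1}$ and equals $\sum dp_i\wedge dq_i$ near $L$;*
- *outside a compact set, $\Omega=dd^c\Phi$, where $\Phi=|w|^2+c\varphi$ for some $c>0$;*
- *the discs $D_z=\{|w|<1\}\times\{z\}$, $z\in\partial\Sigma$, have area 1;*
- *the surfaces $S_w=\{w\}\times\operatorname{int}\Sigma$, $|w|=1$, have area 0.*

*Proof.* Fix a large constant $M$, depending only on $\psi$ and $\zeta$. Choose a positive area form $\tau$ on $\widehat\Sigma$ that equals $dp_2\wedge dq_2$ near $\partial\Sigma$, equals $M\,dd^c\varphi$ near the puncture, and has $\int_\Sigma\tau=1/\pi$.

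The form $\tau-\frac1\pi\zeta_1\wedge\zeta_2$ has integral zero over $\Sigma$. After adjusting the area of $\tau$ on an annulus outside $\Sigma$, we therefore obtain a 1-form $\Lambda_0$ with
$$d\Lambda_0=\tau-\tfrac1\pi\zeta_1\wedge\zeta_2,$$
equal to $p_2\,dq_2$ near $\partial\Sigma$ and to $M\,d^c\varphi$ near the puncture.

Since $|\partial_w\psi|=1$ on the unit circle, the form $\frac1\pi|\partial_w\psi|^2\zeta_1\wedge\zeta_2+d\Lambda_0$ is positive for $w$ in a thin annulus around that circle. Let $\rho(w)$ be a cutoff function supported in this annulus and equal to 1 near the circle. Put
$$\Lambda=\rho\Lambda_0+(1-\rho)M\,d^c\varphi,\qquad
\Omega=\omega_{\mathbb C}+\tfrac\varepsilon\pi\operatorname{Im}(d\psi\wedge\zeta)+\varepsilon^2d\Lambda.$$
By (8),
$$\begin{aligned}\Omega={}&\tfrac i{2\pi}\Theta\wedge\bar\Theta+\varepsilon^2\Big(\tfrac1\pi|\partial_w\psi|^2\zeta_1\wedge\zeta_2+\rho\,d\Lambda_0+(1-\rho)M\,dd^c\varphi\Big)\\&+\varepsilon^2d\rho\wedge(\Lambda_0-M\,d^c\varphi)+\tfrac\varepsilon\pi\operatorname{Im}(\partial_{\bar w}\psi\,d\bar w\wedge\zeta).\end{aligned}$$
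For large $M$, the bracket is a positive form on $\widehat\Sigma$ for every $w$.

Evaluate $\Omega$ on a pair $(\eta,J_{V_1}\eta)$. Let $a=|\Theta(\eta)|$, and let $b$ be the length of the projection of $\eta$ to $\widehat\Sigma$. The last two terms have compact support.

The last term is supported where $\rho=0$. It is bounded by $C(\varepsilon ab+\varepsilon^2b^2)$ with $C$ independent of $M$, so the first two terms dominate it when $M$ is large. The third term is $O(\varepsilon^2ab+\varepsilon^3b^2)$, so they dominate it when $\varepsilon$ is small. Thus $\Omega$ tames $J_{V_1}$.

Finally, replace $p_2\,dq_2$ in $\Lambda_0$ by $h(p_2)\,dq_2$. Here $h=p_2/\varepsilon^2$ near 0, $h=p_2$ outside a small interval, $h'\ge\frac12$, and $|h-p_2|\le1$. The estimates remain valid, and now $\Omega=\sum dp_i\wedge dq_i$ near $L$. The discs $D_z$ have area 1, and $S_w$ has area $\varepsilon^2\int_{\partial\Sigma}\Lambda_0=0$. ∎

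We now place this model in $\mathbb R^4$. Take $U=\{\Phi\le R\}$ so large that $\Omega=dd^c\Phi$ and $J_{V_1}$ is the product structure near $\partial U$ and outside $U$.

The domain $(U,d^c\Phi)$ embeds exactly into $(\mathbb C^2,\lambda_0)$, where $\lambda_0=d^c(|z_1|^2+|z_2|^2)$. To see this, note that $\lambda_0$ restricts to $c\,d^c\varphi$ on the dilated curve $\sqrt c\,\widehat\Sigma$. The symplectic neighbourhood theorem therefore embeds a neighbourhood of $\{0\}\times\{c\varphi\le R\}$ exactly. The backward Liouville flow takes $U$ into this neighbourhood. A dilation of $\mathbb C^2$ restores the scale.

Replace $\omega_0$ by $\Omega$ on the image of $U$. The result is a symplectic form on $\mathbb R^4$ that is standard outside a compact set. By Gromov's theorem ([Gr], [MS, Theorem 9.4.2]), a compactly supported diffeomorphism takes it to $\omega_0$.

**Definition.** $L_k$ is the image of $L$ under this diffeomorphism.

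The discs $D_z$ have class $\beta$ and Maslov index 2. They are holomorphic and have $\Delta=0$. The surfaces $S_w$ have class $\gamma_0$ and Maslov index $2\chi(\Sigma)=-2$. Together with Lemma 12, this shows that $L_k$ satisfies (H).

## 7. The count

**Proposition 13.** *For small $\varepsilon$, the torus $L_k$ has a generic admissible structure $J$ with $|N(J)|=k$.*

*Proof.* **Step 1: reduction to $Y$.** Extend $J_{V_1}$ from a neighbourhood of $U$ to an admissible structure. Every bounded curve then lies in $U$. Indeed, perturb $R$ to make the curve transverse to $\partial U$. By exactness, the area of its part outside $U$ is the boundary integral of $d^c\Phi$, which is nonpositive.

Bounded curves in $Y\setminus L$ also lie in $U$, by the maximum principle. So the moduli spaces in $\mathbb R^4$ and in $Y$ agree. This persists under perturbations inside $U$.

In $Y$, a curve with one end $\gamma_m$ and all other ends multiples of $\beta$ has positive genus. Otherwise its projection would make $\partial\Sigma$ null-homotopic in $\widehat\Sigma$. Hence $\mathcal A=\mathcal E=\emptyset$, and $N$ is the degree of $e$ on $\mathcal C$.

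**Step 2: a deformation in $Y$.** Consider the following path of structures $J_V$.

- First let $V$ be a real constant $\sigma$, decreasing from $3$ to $\varepsilon$. These structures are tamed by the closed forms $\frac i{2\pi}\Theta\wedge\bar\Theta+\tau$.
- Then let $V=(1-t)\varepsilon+tV_1$ for $0\le t\le1$. For small $\varepsilon$, these structures are tamed by $\omega_{\mathbb C}+\tau$.

For these taming forms, $\beta$ has area 1. The class $\gamma_0$ has area $(1-\sigma^2)/\pi$ on the first part and $1/\pi$ on the second. So $\gamma_1$ always has area less than 2. At $\sigma=3$ its area is negative, and $\mathcal C$ is empty.

The planes $\mathbb C\times\{z\}$ with $|z|<1$ are holomorphic and can be moved to infinity in $Y\setminus L$. So bounded curves miss them. Hence bounded curves lie over $\Sigma$, and all their ends lie in $\mathbb H$. Since $V$ is constant outside a compact set, the monotonicity lemma bounds $|w|$ on curves of bounded area.

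Thus compactness, Lemma 6 and the sum operation apply in $Y$, with $\mathcal D=\{D_z\}$. To achieve transversality we perturb the path slightly in a compact region over a disc in the interior of $\Sigma$, through which every main curve passes.

Consider a degenerate limit of $\mathcal C$. Its main curve $u$ has genus one, by Step 1. So there are no nodes, and each piece is attached to $u$ at most once. By (A) and the area bound, the top level consists of $u$ and exactly one disc $D_z$. Thus $u$ has class $\gamma_0$. Either it has the single end $\gamma_0$, and the limit is a sum, or it has the two ends $\gamma_1,-\beta$.

**Step 3: curves of class $\gamma_0$.** There are none on the first part of the path, because the nonnegative form (8) would have integral $-\sigma^2/\pi$.

On the second part, let $\varepsilon\to0$. Curves $u$ as above converge to a $J_0$-building on whose top level $\omega_{\mathbb C}$ integrates to zero. So $w$ is constant on each top-level component, and the top level is a single surface $S_w$. By (A) there is no breaking. Hence, for small $\varepsilon$, the two-ended curves do not exist, and the one-ended curves are close to the circle $\{S_w\}$.

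The normal linearised operator at $S_w$ is $\nu\mapsto(d\nu)^{0,1}$, taken with the complex structures that $J_0$ induces on the two factors. It acts on functions $\nu:\operatorname{int}\Sigma\to T_w\mathbb C$ that converge exponentially at the end to a multiple of $\partial_{q_1}$. Its index is $-1$.

Suppose $(d\nu)^{0,1}=(a\bar\zeta)^{0,1}$ for some $a\in\mathbb C$. Then $\kappa=d\nu-a\bar\zeta$ is complex linear, and Stokes' theorem gives
$$0\le\int\tfrac i{2\pi}\kappa\wedge\bar\kappa=-|a|^2/\pi.$$
So $a=0$ and $\nu$ is constant. The kernel is therefore the tangent line to the circle $\{S_w\}$. The cokernel has real dimension two, and $a\mapsto[(a\bar\zeta)^{0,1}]$ identifies it with $\mathbb C$.

A graph $w(z)$ is $J_V$-holomorphic exactly when $dw-V(w)\bar\zeta$ is complex linear. By Lyapunov–Schmidt reduction, the curves we seek correspond to the zeros of a map $S^1\times[0,1]\to\mathbb C$ of the form
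$$(w,t)\longmapsto\varepsilon\,(1-t+t\bar w^k)+O(\varepsilon^2),$$
with the error measured in $C^1$.

The leading term vanishes exactly where $t=\frac12$ and $w^k=-1$. These $k$ zeros are nondegenerate and have the same local degree. So there are exactly $k$ curves. They lie in $\mathcal M(1,0,0)$ and are regular in the parametrised sense. They all have the same sign, since the coherent orientation is continuous along the circle $\{S_w\}$.

**Step 4: conclusion.** The parametrised space $\mathcal C$ compactifies to a compact oriented surface. Its boundary consists of $\mathcal C$ at the end of the path and of $k$ circles $\{u\}\times\mathcal D$, one for each curve found in Step 3. On each of these circles $e$ has degree $\pm1$, always with the same sign. Hence $e$ has degree $\pm k$ on $\mathcal C$ at the end of the path.

This last space is compact and regular, and has no degenerate limits. So a further small perturbation, making the structure generic in the sense of (F1), does not change the degree. ∎

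## 8. Proof of the Main Theorem

The classes $\beta$ and $\gamma_2$ form a basis. Both have Maslov index 2, and their areas are 1 and 2. This proves statement 1.

A symplectomorphism of $\mathbb R^4$ agrees on any given ball with a compactly supported one. So it suffices to consider compactly supported maps. These transport charts, admissible structures and the number $N$.

Chekanov tori are monotone, and $L_k$ is not. Suppose $L_k$ is equivalent to a product torus. For the product torus, choose a generic admissible $J$ for which both coordinate axes are holomorphic. By positivity of intersection, every bounded curve represents a nonzero nonnegative combination of the two coordinate discs. So it has positive Maslov index.

Hence $\mathcal C=\mathcal A=\emptyset$, and $|N(J)|\le1$ by Lemma 10(a). This contradicts Theorem 11 and Proposition 13, and proves statement 2.

Finally, suppose $\phi(L_k)=L_l$. Area and Maslov index determine the coordinates $(x,y)$ of a class. So, in the two Weinstein charts, $\phi$ acts trivially on $H_1(T^2)$. Its restriction to $T^2$ is therefore isotopic to the identity. Fibrewise rescaling deforms the germ of $\phi$ to the cotangent lift of this restriction.

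After composing with a Hamiltonian isotopy that preserves $L_l$, we may thus assume that $\phi$ identifies the charts near the tori. Then $L_l$ has generic admissible structures with $|N|=k$ and with $|N|=l$. Theorem 11 gives $k=l$. ∎

## References

- [Au] D. Auroux, *Infinitely many monotone Lagrangian tori in ℝ⁶*, Invent. Math. 201 (2015).
- [BEHWZ] F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder, *Compactness results in symplectic field theory*, Geom. Topol. 7 (2003).
- [BHS] J. Brendel, J. Hauber, J. Schmitz, *Semi-local exotic Lagrangian tori in dimension four*, Ann. Inst. Fourier (2026), doi:10.5802/aif.3789.
- [BM] F. Bourgeois, K. Mohnke, *Coherent orientations in symplectic field theory*, Math. Z. 248 (2004).
- [Bo] F. Bourgeois, *A Morse–Bott approach to contact homology*, PhD thesis, Stanford, 2002.
- [Br] J. Brendel, *Local exotic tori*, arXiv:2310.11359.
- [Ch] Yu. Chekanov, *Lagrangian tori in a symplectic vector space and global symplectomorphisms*, Math. Z. 223 (1996).
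- [CM] K. Cieliebak, K. Mohnke, *Compactness for punctured holomorphic curves*, J. Symplectic Geom. 3 (2005).
- [Co] L. Côté, *On linking of Lagrangian tori in ℝ⁴*, arXiv:1806.07853.
- [Da] I. Datta, *Lagrangian cobordisms between enriched knot diagrams*, arXiv:2112.10015.
- [DGI] G. Dimitroglou Rizell, E. Goodman, A. Ivrii, *Lagrangian isotopy of tori in S²×S² and ℂP²*, Geom. Funct. Anal. 26 (2016).
- [DR] G. Dimitroglou Rizell, *The classification of Lagrangians nearby the Whitney immersion*, Geom. Topol. 23 (2019).
- [EH] J. Etnyre, K. Honda, *Cabling and transverse simplicity*, Ann. of Math. 162 (2005).
- [El] Y. Eliashberg, *Topology of 2-knots in ℝ⁴ and symplectic geometry*, The Floer Memorial Volume, Birkhäuser, 1995.
- [EP] Y. Eliashberg, L. Polterovich, *The problem of Lagrangian knots in four-manifolds*, Geometric Topology (Athens, GA, 1993), AMS, 1997.
- [Gi] E. Giroux, *Une structure de contact, même tendue, est plus ou moins tordue*, Ann. Sci. ENS 27 (1994).
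- [Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).
- [HL] R. Hind, S. Lisi, *Symplectic embeddings of polydisks*, Selecta Math. 21 (2015).
- [HS] M. Hutchings, M. Sullivan, *Rounding corners of polygons and the embedded contact homology of T³*, Geom. Topol. 10 (2006).
- [Hu] M. Hutchings, *An index inequality for embedded pseudoholomorphic curves in symplectizations*, J. Eur. Math. Soc. 4 (2002).
- [HZ] R. Hind, J. Zhang, *Hamiltonian knottedness and lifting paths from the shape invariant*, arXiv:2105.04526.
- [LP] J. Lee, T. Parker, *A structure theorem for the Gromov–Witten invariants of Kähler surfaces*, J. Differential Geom. 77 (2007).
- [MS] D. McDuff, D. Salamon, *J-holomorphic curves and symplectic topology*, 2nd ed., AMS, 2012.
- [PS] L. Polterovich, F. Schlenk, *Lagrangian knots and unknots – an essay*, arXiv:2406.15967.
- [Si] R. Siefring, *Relative asymptotic behavior of pseudoholomorphic half-cylinders*, Comm. Pure Appl. Math. 61 (2008).
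- [Vi] R. Vianna, *Infinitely many exotic monotone Lagrangian tori in ℂP²*, J. Topol. 9 (2016).
- [We] C. Wendl, *Automatic transversality and orbifolds of punctured holomorphic curves in dimension four*, Comment. Math. Helv. 85 (2010).
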